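\documentclass[reqno]{amsart}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\L}{\mathcal{L}}
\renewcommand{\S}{\mathsf{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lk}{\mathsf{Lk}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\fB}{\mathfrak{B}}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\Vol}{Vol}

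\title[Chern--Simons theory at two loops in Anosov gauge]{Chern--Simons theory at two loops in axial, Anosov, gauge:\\ a Fried formula and its anomaly}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Dirichlet series built from the periods and the linking numbers of the closed orbits of a three-dimensional contact Anosov flow is shown to continue meromorphically to a half-plane containing the origin. When the series is twisted by an irreducible, acyclic and rigid unitary representation, its value at zero equals a two-loop Chern--Simons invariant if and only if the representation is not real. This extends Fried's formula to an interacting theory, and shows that for real representations the Anosov gauge has an anomaly.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A topological field theory can be quantised in many gauges, and the expectation that the results agree often predicts a theorem. For Abelian $BF$ theory the Lorenz gauge produces the analytic torsion, while the axial gauge defined by a contact Anosov vector field $X$ produces the value at zero of the Ruelle zeta function \cite{HKS}. The predicted equality is Fried's conjecture \cite{Fri}. It holds for volume preserving Anosov flows in dimension three \cite{DGRS}; counterexamples in dimension five have recently appeared in \cite{BL}.

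Schiavina and Stucker \cite{SS} set up Feynman rules for the Anosov gauge, whose propagator $\iota_X(\L_X+s)^{-1}$ is a distribution with a large wavefront set. They recovered the whole zeta function from a quadratic perturbation of $BF$ theory. Their diagrams, like Fried's formula, have at most one loop. It is natural to ask whether the higher-loop invariants of an \emph{interacting} theory are also special values of sums over closed orbits. The wavefront condition of \cite{SS} fails at two loops, because two long orbits can follow each other arbitrarily closely.

On the topological side, the two-loop invariants of Chern--Simons theory are integrals over configuration spaces \cite{AS,Kon,BC,CM}. They can be computed from Morse gradient flows \cite{Fuk,Les}, which have no recurrence. On the dynamical side, the leading asymptotics of average linking numbers of hyperbolic flows are known \cite{Con,CS}, and the value at zero of certain Poincar\'e series is a linking number \cite{DR}. The closest earlier work is that of Park \cite{Par}, see also \cite{CEL}. Park counts closed orbits in the complement of a fibered knot with weights given by linking numbers, and recovers the coloured Jones function of homogeneous braid knots. That count is a formal power series in the homological degree. On a closed manifold one has to sum over the true periods, and the sum diverges exponentially at the point of interest. We know of no earlier continuation of such a sum to that point.

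In this paper we answer the question at two loops. The result is simplest to state for an acyclic unitary character $\chi$ of a rational homology three-sphere $M$, carrying a contact Anosov flow with orientable stable and unstable bundles. For a prime closed orbit $\gamma$, let $\lk(\gamma,\gamma)$ be its self-linking number in the unstable framing, and set
\begin{equation}\label{rankone}
\begin{gathered}
\Lk_\chi(s)=\sum_{\gamma,\gamma'}\lk(\gamma,\gamma')\,n_\gamma n_{\gamma'}+\sum_\gamma \lk(\gamma,\gamma)\,n_\gamma(1+n_\gamma),\\
n_\gamma=\frac{\chi(\gamma)e^{-s\ell(\gamma)}}{1-\chi(\gamma)e^{-s\ell(\gamma)}}.
\end{gathered}
\end{equation}
We show that $\Lk_\chi$ continues meromorphically to a half-plane $\Re s>-c$ and is regular at zero. If $\chi^2\neq1$, then $\Lk_\chi(0)$ is the two-loop invariant of $SU(2)$ Chern--Simons theory at the flat connection defined by $\chi$. If $\chi^2=1$, the two numbers are always different. The same dichotomy holds for non-Abelian representations of any rank (Theorem \ref{thm:main}). Thus independence of the gauge, which is a theorem at one loop, survives at two loops exactly when the representation is not real.

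The mechanism is the following. Two strands that come close can be reconnected, and this reverses the sign of their crossing. Such partner orbits were introduced in quantum chaos by Sieber and Richter \cite{SR}. Partners have different total periods, so their contributions cancel only up to a factor $s$ times a symplectic area. We turn this into an exact identity by Stokes' theorem. The remainder is $s$ times an integral over scales that diverges logarithmically by power counting. After renormalising by the flow, the integrand becomes a correlation function twisted by the symmetric square of the representation. It decays unless the representation is real. In the real case it produces a pole that cancels the factor $s$.

The paper is structured as follows. Section \ref{sec:PT} defines the two-loop invariant and proves its invariance. Section \ref{sec:Lk} introduces the linking zeta function, derives the reconnection identity (Section \ref{sec:reconnect}), removes the ultraviolet cutoff (Section \ref{sec:UV}) and computes the value at zero (Section \ref{sec:value}). Appendix \ref{app:rescaled} contains the estimates on the propagator, and Appendix \ref{app:anomaly} shows that the anomaly does not vanish.

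\section{Two-Loop Perturbation Theory}\label{sec:PT}

\subsection{The interacting theory}

\begin{defn}[Rigid topological data]\label{def:data}
Let $M$ be a closed, connected, oriented three-manifold. Let $E\to M$ be a flat Hermitian bundle of rank $N$ with irreducible holonomy $\rho$. We call $(M,E,\rho)$ \emph{rigid topological data} if
\[
H^\bullet(M,E)=0,\qquad H^1(M,\End E)=0 .
\]
We call $\rho$ \emph{real} if it is conjugate to an orthogonal representation. Equivalently, $\Sym^2E$ has a non-zero parallel section.
\end{defn}

For $N=1$ the second condition says that $M$ is a rational homology sphere. By duality it also gives $H^2(M,\End E)=0$.

Couple $BF$ theory with values in $E$ to a Chern--Simons field for $U(N)\times U(1)$. The result is $U(N+1)$ Chern--Simons theory expanded around $\rho\oplus1$, with the $BF$ fields as off-diagonal components. We study its two-loop diagrams that contain $BF$ propagators. The Casimir element of the gauge group acts on $E\otimes E$ as a multiple of the projection $\kappa$ onto $\Sym^2E$.

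Write $d$ for the twisted de Rham differential. We identify $\Omega^\bullet(M\times M,E\boxtimes E)$ with the graded tensor square of $\Omega^\bullet(M,E)$, and let $\S$ be the swap of the factors. Forms with values in $\End E\boxtimes\End E$ act on this space by exterior multiplication. Commutators are graded, and the supertrace satisfies $\Str((A\otimes A')\S)=\Str(AA')$.

Fix a continuous positive framing $(e_1,e_2,e_3)$ of $M$ and a three-form $\nu$ with $\int\nu=1$. Put
\[
\Pi=\tfrac{N+1}{2N}\,(\nu\otimes1-1\otimes\nu).
\]
Let $\Delta\subset M\times M$ be the diagonal, and let $\mathsf m$ be the composition map $\End E\otimes\End E\to\End E$. The gauge field propagates by the following kernel.

\begin{defn}[Linking form]\label{def:linking}
A \emph{linking form} is a smooth two-form $\Lambda=\kappa\varpi+\lambda$ on $M\times M\setminus\Delta$, with values in $\End E\boxtimes\End E$, such that $d\Lambda=\Pi$ and:
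\begin{itemize}
\item $\varpi$ is an integrable scalar form, supported on nearby pairs $(x,y)$ with $y-x$ in a narrow cone around $\pm(e_1+e_2)$, and near $\Delta$ its distributional differential is the delta form $\delta(y-x)$;
\item $\lambda$ is smooth on $M\times M$, and $\mathsf m(\lambda|_\Delta)=0$;
\item both $\varpi$ and $\lambda$ are odd under the swap.
\end{itemize}
\end{defn}

Any such $\varpi$ can be completed to a linking form. Indeed $\tr\kappa=N(N+1)/2$, so the K\"unneth formula shows that $\kappa\,\delta(y-x)$ is cohomologous to $\Pi$. This gives an odd $\lambda$. The form $\mathsf m(\lambda|_\Delta)$ is closed and traceless, hence the differential of a traceless form. Commutators span the traceless endomorphisms, so it can be removed by adding an odd exact form to $\lambda$. For $N=1$, the integral of $\Lambda$ over a product of disjoint knots is their linking number.

\subsection{Causal propagators}

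Call a pseudodifferential operator on $\Omega^\bullet(M,E)$ \emph{causal} if its kernel is supported on pairs of points joined by a short path whose velocity lies in a narrow convex cone around $e_3$. Let $\mathfrak A$ be the algebra of sums $C+K$, with $C$ causal and $K$ smoothing. A smooth causal kernel vanishes on $\Delta$. Hence $\Str(C+K):=\Str K$ is well defined, and it is a supertrace on $\mathfrak A$.

A \emph{propagator} is an element $P\in\mathfrak A$ of degree $-1$ with $[d,P]=1$. To construct one, choose a smooth frame $\bar e$ close to $e$ and a bump function $\varrho_0$ of integral one near $(0,0,1)\in\R^3$. For a small length scale $L$ set
\begin{equation}\label{mollifier}
\begin{aligned}
S_L&=\int\varrho_0(z)\,e^{-L\L_{z\cdot\bar e}}\,dz,\\
h_L&=\int\varrho_0(z)\int_0^L\iota_{z\cdot\bar e}\,e^{-t\L_{z\cdot\bar e}}\,dt\,dz .
\end{aligned}
\end{equation}
Both operators are causal, $S_L$ is smoothing, and $[d,h_L]=1-S_L$. So $h_L+S_LP_{\mathrm{Hodge}}$ is a propagator, where $P_{\mathrm{Hodge}}=d^*(dd^*+d^*d)^{-1}$.

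For $A,A'\in\mathfrak A$ define
\[
\cV(A\otimes A')=-\Str\big(\Lambda(1-\S)(A\otimes A')\big).
\]
The contribution of $\lambda$ is computed with the supertrace of $\mathfrak A$, by expanding $\lambda$ in a rapidly convergent sum of products. Causal kernels vanish on the support of $\varpi$ away from $\Delta$. Accordingly, the contribution of $\varpi$ is defined as the convergent integral obtained from the smoothing parts of $A$ and $A'$.

\begin{defn}[Two-loop invariant]\label{def:Theta}
For a propagator $P$, set
\begin{equation}\label{Theta}
\Theta(M,\rho,e)=\cV(P\otimes P)-\tfrac{N+1}{N}\Str(\nu P^3).
\end{equation}
\end{defn}

The two terms of $1-\S$ give the dumbbell and the theta graph. The cubic term accounts for the constant gauge transformations. These are the configuration space integrals of \cite{Kon,BC,CM}, with the singularity of each propagator concentrated near one direction, as in \cite{Les}. We include the proof of invariance.

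\begin{prop}\label{prop:invariance}
The number $\Theta(M,\rho,e)$ depends only on $M$, $\rho$ and the homotopy class of the framing $e$.
\end{prop}

\begin{proof}
Forms in the image of $\kappa(1-\S)$ pull back to zero on $\Delta$. So the delta form in $d\varpi$ does not contribute to Stokes' formula, and for $\bA$ of degree $-3$ we get
\[
\cV([d,\bA])=\Str\big(\Pi(1-\S)\bA\big).
\]
Two propagators satisfy $P'-P=[d,Q]$ with $Q=PP'\in\mathfrak A$. Along the segment joining them,
\[
\tfrac{d}{dt}(P\otimes P)=[d,Q\otimes P-P\otimes Q]-Q\otimes1+1\otimes Q .
\]
The functional $\cV$ vanishes on the last two terms, since the identity is causal and $\mathsf m(\lambda|_\Delta)=0$. In the first term, the part without $\S$ vanishes for reasons of degree. The part with $\S$ gives
\[
\tfrac{d}{dt}\cV(P\otimes P)=\tfrac{N+1}{N}\Str(\nu[Q,P]).
\]
On the other hand, $\frac{d}{dt}P^3=[d,QP^2+P^2Q-PQP]+[Q,P]$ and $d\nu=0$. Hence \eqref{Theta} is independent of $P$.

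Since $H^2(M,\End E)=0$, we may choose $P$ so that its smoothing part vanishes near $\Delta$. The dumbbell then vanishes, and the theta graph is the integral of $\Lambda$ against a smooth closed form supported away from $\Delta$. Two linking forms with the same $\nu$ differ by a closed form with no residue on $\Delta$. It is exact, because $H^2(M\times M,\End E\boxtimes\End E)=0$. So $\Theta$ is independent of $\Lambda$.

If $\nu$ changes by $d\mu$, we can add $\frac{N+1}{2N}(\mu\otimes1-1\otimes\mu)$ to $\lambda$. The two terms of \eqref{Theta} then change by $\mp\frac{N+1}{N}\Str(\mu P^2)$, and these changes cancel. Finally, data with sufficiently narrow cones are admissible for all nearby framings.
\end{proof}

\section{Linking Zeta Function in Perturbative Field Theory}\label{sec:Lk}

From now on $(M,E,\rho)$ are rigid topological data, and $X$ is the Reeb field of a smooth contact form $\alpha$ with $\alpha\wedge d\alpha>0$. Its flow $\phi_t$ is assumed to be Anosov. As in \cite{SS}, the stable and unstable bundles are assumed orientable.

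Choose H\"older vector fields $e_u,e_s$ spanning these bundles, with $d\alpha(e_u,e_s)=1$. We use the framing $e=(e_u,e_s,X)$. We have
\[
d\phi_te_u=J_te_u,\qquad d\phi_te_s=J_t^{-1}e_s,\qquad J_t=\exp\int_0^tr\circ\phi_{t'}\,dt' .
\]
After averaging the length of $e_u$ along the flow, $r$ is positive and all $X^kr$ are H\"older. Integrals over $M$ are taken with respect to $\alpha\wedge d\alpha$. The letters $a,c>0$ denote small constants and $C$ a large one. They may change from line to line, and only $C$ may depend on the spectral parameter $s$.

\subsection{The linking zeta function}

Let $\gamma$ be a closed orbit, not necessarily prime, with period $\ell(\gamma)$ and multiplicity $m(\gamma)$. Write $U_\gamma(t',t)$ for parallel transport from $\gamma(t)$ to $\gamma(t')$. With $\Lambda$ pulled back to the torus of parameters $(t,t')$, define
\begin{align*}
\lk_\rho(\gamma,\gamma')&=\int\tr\big(\Lambda\cdot U_\gamma(t+\ell(\gamma),t)\otimes U_{\gamma'}(t'+\ell(\gamma'),t')\big),\\
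\slk_\rho(\gamma)&=\int_{0<t'-t<\ell(\gamma)}\tr\big(\Lambda\cdot (U_\gamma(t+\ell(\gamma),t')\otimes U_\gamma(t',t))\circ\mathrm{flip}\big).
\end{align*}
The integrands are bounded, since $\varpi$ vanishes in the direction of the flow.

These twisted linking numbers do not depend on $\Lambda$. Indeed, for fixed $\nu$, two linking forms differ by $d(\kappa\xi+\mu)$, where $\xi$ is supported in the cones of Definition \ref{def:linking} and $\mu$ is smooth and odd. The only boundary term in Stokes' formula involves $\mathsf m(\mu|_\Delta)$, which is closed and hence exact. A change of $\nu$ adds forms of bidegree $(2,0)$ and $(0,2)$, which do not contribute.

\begin{defn}[Linking zeta function]
For $\Re s\gg0$, set
\begin{equation}\label{Lk}
\Lk_\rho(s)=\sum_{\gamma,\gamma'}\frac{\lk_\rho(\gamma,\gamma')}{m(\gamma)m(\gamma')}\,e^{-s(\ell(\gamma)+\ell(\gamma'))}+\sum_\gamma\frac{\slk_\rho(\gamma)}{m(\gamma)}\,e^{-s\ell(\gamma)} .
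\end{equation}
\end{defn}

For $N=1$, summing over the iterates of the prime orbits gives \eqref{rankone}. The series converges absolutely for $\Re s\gg0$. To see this, take $\varpi=O(\mathrm{dist}^{-2})$ and recall that distinct strands of $\gamma\cup\gamma'$ are at distance at least $e^{-C(\ell(\gamma)+\ell(\gamma'))}$.

\subsection{Feynman diagrams for the contact gauge}\label{sec:diagrams}

The propagator in the contact gauge is $P(s)=\iota_X(\L_X+s)^{-1}$. Fix a small $\tau>0$ and a smooth function $\vartheta$ that equals $0$ for $t\le\tau$ and $1$ for $t\ge2\tau$. Split
\[
P(s)=P_0(s)+P_\infty(s),\qquad P_\infty(s)=\iota_X\int\vartheta(t)e^{-t(\L_X+s)}\,dt .
\]
In a kernel, primes refer to the target point. We write $(\xi_1,\xi_2,\xi_3)$ for the values of a covector on $(e_u,e_s,X)$. We use three known facts.

\medskip\noindent\textbf{(a)} The resolvent continues meromorphically to $\mathbb C$, with poles at the Pollicott--Ruelle resonances. Its wavefront set is bounded as in \cite[Proposition 3.3]{DZ}, locally uniformly in $s$. For any cutoff $\vartheta$ supported in $[t_0,\infty)$ and constant for large $t$, this bound shows that $\iota_X\int\vartheta e^{-t(\L_X+s)}dt$ has wavefront set in
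\begin{equation}\label{WF}
\{\xi_3=\xi_3'=0\}\cap\Big(\{x'=\phi_tx,\ \xi=-d\phi_t^{\top}\xi',\ t\ge t_0\}\cup\{\xi_1'=\xi_2=0\}\Big).
\end{equation}
The order of this distribution is bounded for $\Re s>-1$.

\medskip\noindent\textbf{(b)} Since $E$ is unitary and acyclic, $s=0$ is not a resonance \cite[Section 7]{DGRS}.

\medskip\noindent\textbf{(c)} Let $W$ be a flat Hermitian bundle, with transport $U_T(x)\colon W_x\to W_{\phi_Tx}$. Let $\pi_W(y,x)\colon W_x\to W_y$ be the orthogonal projection onto the values of parallel sections. For H\"older sections $\Phi(x,y)\colon W_y\to W_x$,
\begin{equation}\label{mixing}
\int_M\tr\big(U_T(x)\Phi(x,\phi_Tx)\big)dx=\frac1{\Vol M}\iint\tr(\pi_W\Phi)\,dx\,dy+O\big(e^{-cT}\|\Phi\|_{C^a}\big).
\end{equation}
This follows from the essential spectral gap of contact Anosov flows on vector bundles \cite{FT}; for finite holonomy, \cite{Liv} suffices. Indeed, the spectral projector of a purely imaginary resonance $s$ is an orthogonal projector in $L^2$, and it is a residue of both the forward and the backward resolvent. Its range is therefore smooth. An element $u$ of the range satisfies $du=-s\,\alpha\, u$, so that $s\,u\,d\alpha=0$. Thus $s=0$ and $u$ is parallel. Expansion in products and mollification then give \eqref{mixing}.

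\medskip

By \eqref{WF}, the kernel of $P_\infty$ contracts $\xi_1$ and expands $\xi_2$ strictly. The kernel of $P_0$ does so weakly, and it preserves $\xi_3$ up to sign. A closed chain of propagators joined at smooth vertices therefore satisfies the wavefront condition of \cite{SS}, provided it contains at least one $P_\infty$. We discard closed chains that consist of $P_0$ alone. With this convention, for a \emph{smooth} two-form $\mu$ on $M\times M$, the flat supertrace
\begin{equation}\label{amplitude}
\cV_\mu(s)=-\Str^\flat\big(\mu(1-\S)(P(s)\otimes P(s))\big)
\end{equation}
is meromorphic on $\mathbb C$, with poles only at resonances.

For odd $\mu$ and $\Re s\gg0$, the amplitude \eqref{amplitude} is the series \eqref{Lk} with $\mu$ in place of $\Lambda$. To check this, note that only the $(1,1)$ part of $\mu$ contributes, by degree and because $\iota_X^2=0$. A term $\mu_1\otimes\mu_2$ gives
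\[
\Str^\flat(\mu_1P)\Str^\flat(\mu_2P)+\Str^\flat(\mu_1P\mu_2P).
\]
Guillemin's trace formula, see \cite{DZ}, turns these into the two sums of \eqref{Lk}. Every orbit counts with sign $+1$, since its Poincar\'e map $\mathcal P_\gamma$ has $\det(1-\mathcal P_\gamma)<0$.

It remains to deal with the singular part $\kappa\varpi$ of $\Lambda$.

\subsection{The reconnection identity}\label{sec:reconnect}

We first choose coordinates adapted to the flow. Fix a smooth frame $(\bar e_1,\bar e_2,X)$ with $\bar e_1,\bar e_2\in\ker\alpha$. Let $\exp_m$ be defined by the flows of the vector fields with constant coefficients in this frame. Along the curves $t\mapsto\exp_m(tZ)$ the value of $\alpha$ on the velocity is constant. For $\zeta\in\R^2$ and small $\sigma$, let
\[
\Psi_{m,\epsilon}(\zeta,\sigma)=\phi_t\big(\exp_m\epsilon(\zeta_1e_u+\zeta_2e_s)\big),\qquad\text{where }\log J_t(m)=\sigma .
\]
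Put $D_\sigma=\mathrm{diag}(e^{-\sigma},e^{\sigma})$. Below, $O(\epsilon^a)$ refers to $C^k$ norms in these rescaled coordinates, for each $k$, uniformly in $m$. By H\"older continuity of $e$ and of the $X^kr$, for $\tilde m=\Psi_{m,\epsilon}(\tilde\zeta,\tilde\sigma)$ we have
\begin{equation}\label{transition}
\Psi_{\tilde m,\epsilon}^{-1}\Psi_{m,\epsilon}(\zeta,\sigma)=\big(D_{\tilde\sigma}^{-1}(\zeta-\tilde\zeta),\,\sigma-\tilde\sigma\big)+O(\epsilon^a).
\end{equation}

Fix a bump function $b(\zeta,\sigma)\geq0$ of integral one. Let $b_{m,\epsilon}$ be $b\circ\Psi_{m,\epsilon}^{-1}$, divided by its integral against $r(m)dm$. Then \eqref{transition} gives
\begin{equation}\label{partition}
\int_Mb_{m,\epsilon}\,r(m)\,dm=1,\qquad\epsilon^2\,b_{m,\epsilon}\circ\Psi_{m,\epsilon}=b+O(\epsilon^a).
\end{equation}
Average the frames $(e^{-\sigma}\partial_{\zeta_1},e^{\sigma}\partial_{\zeta_2})$ of the charts $\Psi_{m,1}$ against this partition of unity. Project the result to $\ker\alpha$ along $X$, and append $X$. This gives smooth frames $e^\epsilon$. By \eqref{transition}, the transversal components of $e^\epsilon$ agree with each nearby chart frame up to $O(\epsilon^a)$, also after differentiation in $\log\epsilon$.

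Parametrise a punctured neighbourhood of $\Delta$ by $(m,z)\in M\times(\R^3\setminus0)$, through
\[
x=\exp_m(-z\cdot e^{|z|}),\qquad y=\exp_m(z\cdot e^{|z|}).
\]
The swap acts by $z\mapsto-z$. Let $\omega$ be the pull-back to $\R^3\setminus0$ of an odd two-form on the sphere, of integral one, supported near $\pm(1,1,0)/\sqrt2$. Let $\psi=1$ on $[0,\frac12]$ and $\psi=0$ on $[1,\infty)$, and write $\psi_\epsilon=\psi(|z|/\epsilon)$. We take $\varpi=\psi_{\epsilon_0}\omega$, with $\epsilon_0\ll\tau$ small. For $\Re s\gg0$, dominated convergence gives
\begin{equation}\label{cutoff}
\Lk_\rho(s)=\cV_\lambda(s)+\lim_{\epsilon\to0}\cV_{\kappa(\psi_{\epsilon_0}-\psi_\epsilon)\omega}(s).
\end{equation}
Only $P_\infty$ contributes to the second term.

Next we join the identity to the swap. For $\theta\in[0,1]$ and small $w\in\R^3$, let
\begin{gather*}
z'=(1-2\theta)z+\theta(1-\theta)|z|w,\\
x'=\exp_m(-z'\cdot e^{|z|}),\qquad y'=\exp_m(z'\cdot e^{|z|}).
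\end{gather*}
Let $\cY$ be the ten-dimensional space of parameters $(m,z,\theta,w)$, and define $\Upsilon\colon\cY\to M^4$ by $\Upsilon=(x',y';x,y)$. Then $(x',y')=(x,y)$ at $\theta=0$, and $(x',y')=(y,x)$ at $\theta=1$. Put $\Omega=\omega\wedge\varrho(w)d^3w$, where $\varrho$ is a bump function of integral one with small support.

Near the total diagonal of $M^4$, we trace the kernel of $P_\infty\otimes P_\infty$ against $\kappa$, using parallel transport. This gives a scalar four-current $\mathsf k(s)$. It is shown in Section \ref{sec:UV} that $\Upsilon^*\mathsf k$ is well defined on the support of $\Omega$, and on each slice of constant $\theta$. Since $\kappa$ absorbs the flip of the fibres, we can orient $\cY$ so that
\[
\cV_{\kappa(\psi_{\epsilon_0}-\psi_\epsilon)\omega}(s)=\int_{\partial\cY}(\psi_{\epsilon_0}-\psi_\epsilon)\,\Omega\wedge\Upsilon^*\mathsf k(s).
\]

Near $\Delta$ and for $\Re s\gg0$, the kernel of $P_\infty$ is $e^{-st}$ times the closed current carried by $\{x'=\phi_tx\}$. On that set $dt=\alpha(x')-\alpha(x)$, because the flow preserves $\alpha$. Hence, for all $s$,
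\[
d\,\Upsilon^*\mathsf k=-s\,f\wedge\Upsilon^*\mathsf k,\qquad f=\alpha(x')+\alpha(y')-\alpha(x)-\alpha(y).
\]
Write $\dot\psi_\epsilon=\epsilon\partial_\epsilon\psi_\epsilon$. Stokes' theorem now gives the \emph{reconnection identity}
\begin{equation}\label{reconnection}
\cV_{\kappa(\psi_{\epsilon_0}-\psi_\epsilon)\omega}(s)=B(\epsilon_0,s)-B(\epsilon,s)+s\int_\epsilon^{\epsilon_0}F(\epsilon',s)\frac{d\epsilon'}{\epsilon'},
\end{equation}
where
\begin{align*}
B(\epsilon,s)&=\int_\cY d\psi_\epsilon\wedge\Omega\wedge\Upsilon^*\mathsf k(s),\\
F(\epsilon,s)&=\int_\cY\dot\psi_\epsilon\,\Omega\wedge f\wedge\Upsilon^*\mathsf k(s).
\end{align*}

\subsection{Removal of the ultraviolet cutoff}\label{sec:UV}

Insert \eqref{partition} into these integrals, and rescale $z$ by $\epsilon$. Each piece becomes an integral over a fixed compact set of parameters $(\zeta,\sigma,z,\theta,w)$. Set $Z=D_\sigma(z_1,z_2)$ and $Z'=D_\sigma(z_1',z_2')$. The transversal coordinates of the four points are then given by a map
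\begin{equation}\label{G}
G_{m,\epsilon}=G_0+O(\epsilon^a),\qquad G_0=\big((\zeta-Z',\zeta-Z),\,(\zeta+Z',\zeta+Z)\big)\in\R^4\times\R^4 .
\end{equation}
Their flow coordinates differ by $O(\epsilon)$.

To find the size of $f$, apply Cartan's homotopy formula along the two curves from $m$ to $x$ and to $y$. The integrals of $\alpha$ along these curves cancel, and $d\alpha=\epsilon^2(1+O(\epsilon))\,d\zeta_1\wedge d\zeta_2$ in the chart. It follows that
\begin{equation}\label{flux}
\begin{gathered}
\epsilon^{-2}f=f_0+O(\epsilon^a),\\
f_0=(Z_1'dZ_2'-Z_2'dZ_1')-(Z_1dZ_2-Z_2dZ_1).
\end{gathered}
\end{equation}
The factor $\epsilon^2$ in $f$ exactly compensates the factor $\epsilon^{-2}$ in the partition of unity.

Near $\Delta$, the kernel of $P_\infty$ is determined by its restriction to a pair of transversal discs. It is pulled back from there along the flow, up to the factor $e^{-s(t'-t)}$, where $t'-t$ is the difference of the flow coordinates. Let $p=p_{m,\epsilon}(s)$ be its pull-back under
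\[
(\zeta',\zeta)\mapsto(\Psi_{m,\epsilon}(\zeta',0),\Psi_{m,\epsilon}(\zeta,0)),
\]
multiplied by a fixed cutoff equal to one on a large ball of $\R^4$. We obtain
\begin{equation}\label{localF}
\begin{gathered}
F(\epsilon,s)=\int_M\Big(\int\big(\Xi_0+O(\epsilon^a)\big)\wedge G_{m,\epsilon}^*\tr\kappa(p\otimes p)\Big)r(m)\,dm,\\
\Xi_0=b\,\dot\psi_1\,\Omega\wedge f_0 .
\end{gathered}
\end{equation}
The same formula holds for $\epsilon^2B(\epsilon,s)$, with $b\,d\psi_1\wedge\Omega$ in place of $\Xi_0$.

Fix $\varkappa<1$ close to $1$ and a large integer $n_0$. For compactly supported currents on $\R^4$, define
\begin{gather*}
\cC=\{\xi_1'^2+\xi_2^2\le\varkappa(\xi_1^2+\xi_2'^2)\},\\
\|p\|=\sup_\xi\langle\xi\rangle^{-n_0}|\hat p(\xi)|+\sup_{\xi\notin\cC}\langle\xi\rangle^{n_0+10}|\hat p(\xi)| .
\end{gather*}

\begin{lemma}\label{lem:pairing}
There is $k$ such that, for $G$ near $G_0$ in $C^k$,
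\[
\Big|\int\Xi\wedge G^*(p_1\otimes p_2)\Big|\le C\|\Xi\|_{C^k}\|p_1\|\|p_2\| ,
\]
and the integral is Lipschitz in $G\in C^k$ with the same bound. This also holds on each slice of constant $\theta$.
\end{lemma}

\begin{proof}
We claim that for $(\xi,\eta)\in\cC\times\cC\setminus0$, the phase $(\xi,\eta)\cdot G_0$ has no critical point in the variables $(\zeta,z,w)$.

At $\theta=0$, a critical point requires $\xi'=-\xi$ and $\eta'=-\eta$. At $\theta=1$, it requires $\xi'=-\eta$ and $\eta'=-\xi$. For $0<\theta<1$, it requires $\xi=\eta=-\xi'=-\eta'$. In each case, adding the inequalities that define $\cC$ forces $\xi=\eta=0$.

Insert the Fourier inversion formula for $p_1\otimes p_2$. On a conic neighbourhood of $\cC\times\cC$, integration by parts in $(\zeta,z,w)$ gives rapid decay. Outside it, $\hat p_1\otimes\hat p_2$ decays like $|(\xi,\eta)|^{-10}$. This is integrable on $\R^8$ even after one differentiation in $G$.
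\end{proof}

We write $\fB(p_1,p_2)=\int\Xi_0\wedge G_0^*(p_1\otimes p_2)$ for the limiting bilinear form.

The flow renormalises $p$ to unit scale. Fix a small $\delta>0$, and take $\epsilon_0\ll\delta$. Define $T_\pm>0$ by $J_{T_+}(m)=J_{-T_-}(m)^{-1}=\delta/\epsilon$, and put
\[
x_-=\phi_{-T_-}m,\qquad x_+=\phi_{T_+}m,\qquad T=T_-+T_+ .
\]
Then $\epsilon\le Ce^{-cT}$. The flow of $X/r$ preserves $r\,dm$, and it takes $x_-$ to $m$ and $m$ to $x_+$ in time $\log(\delta/\epsilon)$. So $(m,\epsilon)\mapsto(x_-,T)$ is a change of variables with
\begin{equation}\label{jacobian}
r(m)\,dm\,\frac{d\epsilon}\epsilon=\tfrac12\,r(x_-)r(x_+)\,dx_-\,dT .
\end{equation}

Choose a smooth partition of unity $(\vartheta_n)_{n\ge0}$ on $\R$. Here $\vartheta_0$ is supported in $[0,\infty)$, and the $\vartheta_n$ with $n\geq1$ are translates of one function, supported in $[-n,2-n]$. Inserting $\vartheta_n(t-T)$ into $P_\infty$ gives $p=\sum_{0\le n\le T+2}p_n$. Let $U_-\colon E_{x_-}\to E_m$ and $U_+\colon E_m\to E_{x_+}$ denote transport along the orbit.

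\begin{prop}\label{prop:rescaled}
The following hold locally uniformly for $\Re s>-1$, away from the resonances.
\begin{enumerate}
\item $\|p_n\|\le Ce^{-(T-n)\Re s}$.
\item For fixed $T$, the set of $x_-$ with $p_n\ne0$ has volume at most $Ce^{-cn}$.
\item There are currents $g_n(x_-,x_+;s)$ with values in $\mathrm{Hom}(E_{x_+},E_{x_-})$, defined for all pairs $(x_-,x_+)\in M\times M$, and a constant $C_0$ independent of $s$, such that for $n\le T/2$
\[
\big\|p_n-e^{-sT}U_-g_nU_+\big\|\le Ce^{-(T-n)\Re s}\,e^{C_0n-cT}.
\]
They satisfy $\|g_n\|\le Ce^{n\Re s}$. They are H\"older in $(x_-,x_+)$, with constant $Ce^{n\Re s+C_0n}$. They vanish outside a subset of $M\times M$ of measure at most $Ce^{-cn}$.
\end{enumerate}
All these objects are meromorphic in $s$. The same bounds hold near a resonance after multiplication by a polynomial that cancels the pole.
\end{prop}

The proof is given in Appendix \ref{app:rescaled}. We first use the proposition to dispose of the boundary term in \eqref{reconnection}.

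\begin{lemma}\label{lem:boundary}
For $\Re s\gg0$, we have $B(\epsilon,s)\to0$ as $\epsilon\to0$.
\end{lemma}

\begin{proof}
For $\Re s$ large, $\|p\|\le C$ and $\|p_0\|=o(\epsilon^2)$. So the terms containing $p_0$ tend to zero. The other pieces of $p$ are carried by graphs of return maps of the transversal disc.

By the closing lemma, a return with time in $[j,j+1]$ occurs only when $m$ is within $C\epsilon$ of a closed orbit of period $j+O(1)$. Such $m$ have volume at most $C\epsilon^2e^{C_0j}$. Hence the terms containing a return time larger than $j_0$ contribute at most $C\sum_{j\ge j_0-1}e^{(C_0-\Re s)j}$, uniformly in $\epsilon$.

For small $\epsilon$, the remaining returns are iterates of the Poincar\'e map of a single prime orbit. After rescaling they converge to affine maps with a common fixed point. Let $u_1,u_2$ be the first coordinates of $x,y$, measured from this point, and $u_1',u_2'$ those of $x',y'$. On the support of the limiting currents, $u_i'=\mu_iu_i$ with $\mu_i>1$.

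On the image of $G_0$ we have $u_1'+u_2'=u_1+u_2$ and $u_1\neq u_2$. Together these conditions force $u_1$ and $u_2$ to have opposite signs. It follows that $Z_1'-Z_1$ is non-zero and has the sign of $Z_1$. This contradicts
\[
z_1'-z_1=\theta\big(-2z_1+(1-\theta)|z|w_1\big),
\]
as $w$ is small. So these terms vanish for small $\epsilon$. Now let $j_0\to\infty$.
\end{proof}

Combining the lemma with \eqref{cutoff} and \eqref{reconnection}, we have for $\Re s\gg0$
\begin{equation}\label{master}
\Lk_\rho(s)=\cV_\lambda(s)+B(\epsilon_0,s)+s\int_0^{\epsilon_0}F(\epsilon,s)\frac{d\epsilon}\epsilon .
\end{equation}
The first two terms are meromorphic for $\Re s>-1$, with poles only at resonances. To treat the last one, take $W=\Sym^2E$ and define
\begin{equation}\label{A}
\begin{gathered}
\Phi_{n,n'}=\tfrac12r(x_-)r(x_+)\,\kappa\,\fB(g_n,g_{n'})\,\kappa,\\
A(s)=\frac1{\Vol M}\sum_{n,n'}\iint\tr(\pi_W\Phi_{n,n'})\,dx_-dx_+ .
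\end{gathered}
\end{equation}
By Proposition \ref{prop:rescaled}(3), this sum converges exponentially for $|\Re s|<c$. If $\rho$ is not real, then $\pi_W=0$ and $A=0$.

\begin{prop}\label{prop:continuation}
The integral in \eqref{master} continues meromorphically to a half-plane $\Re s>-c$. Its poles are at resonances, apart from a possible simple pole at $s=0$ with residue $A(0)/2$.
\end{prop}

\begin{proof}
Use \eqref{localF} and \eqref{jacobian}. Up to a region where $T$ is bounded, the integral becomes $\int_{T_1}^\infty\mathfrak f(T,s)\,dT$, where $\mathfrak f$ is an integral over $x_-$. Expand $p\otimes p=\sum p_n\otimes p_{n'}$. By Lemma \ref{lem:pairing} and Proposition \ref{prop:rescaled}(1),(2), the $(n,n')$ term of $\mathfrak f$ is bounded by
\begin{equation}\label{crude}
Ce^{-(2T-n-n')\Re s}\,e^{-c\max(n,n')} .
\end{equation}
For $\Re s>0$ the sum of these bounds decays exponentially in $T$. This gives the continuation to $\Re s>0$.

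Now let $|\Re s|$ be small, and fix a small $c_1>0$. By \eqref{crude}, the terms with $\max(n,n')>c_1T$ add up to $O(e^{-cT})$. In the other terms we replace $G_{m,\epsilon}$ by $G_0$, the test form by $\Xi_0$, and $p_n$ by $e^{-sT}U_-g_nU_+$. If $c_1$ is small, the total error is $O(e^{-cT})$.

The limiting form $\fB$ does not depend on $m$. Moreover, $\kappa$ commutes with transport, and $U_+U_-$ is the transport from $x_-$ to $\phi_Tx_-$. So the $(n,n')$ term has become
\[
e^{-2sT}\int_M\tr\big(U_T(x_-)\,\Phi_{n,n'}(x_-,\phi_Tx_-)\big)\,dx_- ,
\]
with $U_T$ acting on $W$. The H\"older norm of $\Phi_{n,n'}$ is at most $Ce^{C_0'c_1T}$, where $C_0'$ is independent of $s$ and $c_1$. After decreasing $c_1$ once more, \eqref{mixing} gives
\[
\mathfrak f(T,s)=e^{-2sT}A(s)+O(e^{-cT}),\qquad|\Re s|<c .
\]
Thus the integral equals $A(s)e^{-2sT_1}/(2s)$ plus a function whose only poles in this strip are resonances.
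\end{proof}

\subsection{Computation of the value at zero}\label{sec:value}

\begin{prop}\label{prop:value}
$\cV_\lambda(0)+B(\epsilon_0,0)=\Theta(M,\rho,e)$.
\end{prop}

\begin{proof}
By fact (b), $P=P(0)$ exists, and $[d,P]=1$. With the operators \eqref{mollifier}, set $P^L=P_0^L+P_\infty^L$, where
\[
P_0^L=h_L(1+S_L)+S_LP_0S_L,\qquad P_\infty^L=S_LP_\infty S_L .
\]
The operator $P_0^L$ is causal and $P_\infty^L$ is smoothing. Also
\[
[d,P^L]=(1-S_L)(1+S_L)+S_L^2=1 .
\]
So $P^L$ is a propagator in the sense of Section \ref{sec:PT}, and it computes $\Theta$ for every small $L$.

For small $L$, the kernel of $P_\infty^L$ is closed on the neighbourhood of $\Delta$ used in Section \ref{sec:reconnect}. Therefore \eqref{reconnection} holds for this kernel with $s=0$. The kernel is smooth, so its boundary term at scale $\epsilon$ is $O(\epsilon)$. Indeed, the $d\zeta_1\wedge d\zeta_2\wedge d\theta$ components contribute $\epsilon^3$, against $\epsilon^{-2}$ from \eqref{partition}. Letting $\epsilon\to0$, we get
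\[
\Theta=-\Str\big(\lambda(1-\S)(P^L\otimes P^L)\big)+B^L-\tfrac{N+1}N\Str\big(\nu(P^L)^3\big),
\]
where $B^L$ is $B(\epsilon_0,0)$ with $P_\infty^L$ in place of $P_\infty$. Closed chains of $P_0^L$ alone do not contribute, by the definition of $\Str$.

The operator $S_L$ is an average of pull-backs by diffeomorphisms that tend to the identity. The operator $h_L$ is $L$ times such an average, composed with contractions. Hence $P_0^L\to P_0$ and $P_\infty^L\to P_\infty$ in the H\"ormander topologies of arbitrarily small conic neighbourhoods of their wavefront bounds. Products and pull-backs are sequentially continuous in these topologies \cite[Section 8.2]{Hor}. So the first two terms converge to $\cV_\lambda(0)$ and $B(\epsilon_0,0)$.

The cubic term converges to a sum of flat supertraces of products $\nu P_iP_jP_k$, with $i,j,k\in\{0,\infty\}$ not all zero. The kernels of $P_0$ and $P_\infty$ are annihilated by contraction with $X$ in each variable. The top-degree integrand on $M^3$ is then annihilated by $\iota_X$ at a vertex not carrying $\nu$. Hence it vanishes.
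\end{proof}

Equation \eqref{master} and Propositions \ref{prop:continuation} and \ref{prop:value} give $\Lk_\rho(0)=\Theta+\frac12A(0)$. In Appendix \ref{app:anomaly} we prove that $A(0)$ is a non-zero real number whenever $\rho$ is real. We have arrived at the main result.

\begin{thm}\label{thm:main}
Let $(M,E,\rho)$ be rigid topological data. Let $X$ be a smooth contact Anosov vector field on $M$, with orientable stable and unstable bundles, and let $e=(e_u,e_s,X)$.
\begin{enumerate}
\item The linking zeta function $\Lk_\rho$ continues meromorphically to a half-plane $\Re s>-c$, with $c>0$. Its poles are Pollicott--Ruelle resonances of $\L_X$ on $\Omega^\bullet(M,E)$, and it is holomorphic at $s=0$.
\item If $\rho$ is not real, then
\[
\Lk_\rho(0)=\Theta(M,\rho,e).
\]
\item If $\rho$ is real, then $\Lk_\rho(0)-\Theta(M,\rho,e)=\frac12A(0)$ is a non-zero real number.
\end{enumerate}
\end{thm}

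In particular, for non-real $\rho$, the value $\Lk_\rho(0)$ is the same for all contact Anosov flows with homotopic framings. It is therefore constant under deformations through contact Anosov flows.

\begin{rmk}[Examples]
The unit tangent bundle of a hyperbolic triangle orbifold is a rational homology sphere, and its geodesic flow is contact Anosov with orientable bundles. Every character that is non-trivial on the fibre is acyclic. Irreducible $SU(2)$ representations sending the fibre to $-1$ give rigid data and are not real. They occur, for instance, on the Brieskorn sphere $\Sigma(2,3,7)$. Case (3) occurs for the character of order two associated with the orbifold $S^2(5,5,5)$.
\end{rmk}

\begin{rmk}[Untwisted series]
Acyclicity was used only at $s=0$. The series \eqref{rankone} with $\chi=1$ therefore also continues meromorphically to $\Re s>-c$, for every such flow on a rational homology sphere. We make no claim about its behaviour at zero.
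\end{rmk}

\appendix

\section{Proof of Proposition \ref{prop:rescaled}}\label{app:rescaled}

We begin with a distortion estimate. Let $\mathsf e_{m,\epsilon}(z)=\exp_m(\epsilon z\cdot e(m))$, for $z$ in a fixed ball of $\R^3$. If $t\ge0$ and $J=J_t(m)$ satisfies $\epsilon J\le C\delta$, then in every $C^k$ norm
\begin{equation}\label{distortion}
\mathsf e_{\phi_tm,\epsilon J}^{-1}\circ\phi_t\circ\mathsf e_{m,\epsilon}(z)=(z_1,J^{-2}z_2,J^{-1}z_3)+O(\epsilon J).
\end{equation}
To see this, factor $\phi_t$ into steps of unit time. In these charts the $j$-th step is a linear map of norm one plus $O(\epsilon J_j(m))$. These errors form a geometric series. The same estimate holds backwards in time, with $z_1$ and $z_2$ exchanged.

Let $H_y^{t}=\phi_t\circ\mathsf e_{\phi_{-t}y,\,\delta J_{-t}(y)}$. For $t'\ge2t$, \eqref{distortion} gives
\[
H_y^{t'}(z)=H_y^t(z_1,0,0)+O(e^{-ct}).
\]
So $H_y^t(z)$ converges exponentially in $C^k$ to a curve $h^u_y(z_1)$. This is the usual linearising parametrisation of the strong unstable leaf of $y$. It is H\"older in $y$, since $H^t_y$ is H\"older with constant $Ce^{C_0t}$. Define $h^s_y$ in the same way for the stable leaf. Then
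\begin{equation}\label{limitmaps}
\begin{aligned}
\phi_{T_+}\Psi_{m,\epsilon}(\zeta,0)&=h^u_{x_+}(\zeta_1)+O(e^{-cT}),\\
\phi_{-T_-}\Psi_{m,\epsilon}(\zeta',0)&=h^s_{x_-}(\zeta_2')+O(e^{-cT}).
\end{aligned}
\end{equation}

\medskip\noindent\emph{Proof of (3).}
Let $Q_n(s)=\iota_X\int\vartheta_n(t)e^{-t(\L_X+s)}dt$. Define $g_n$ as the pull-back of its kernel under
\[
(\zeta',\zeta)\mapsto(h^s_{x_-}(\zeta_2'),h^u_{x_+}(\zeta_1)),
\]
multiplied by the fixed cutoff. For $n\le T/2$, the group law shows that $p_n$ is $e^{-sT}U_-(\cdot)U_+$ applied to the pull-back of the same kernel under the left sides of \eqref{limitmaps}.

A non-zero covector in \eqref{WF} has $(\xi_1,\xi_2')\ne0$. So the pull-back defining $g_n$ is transversal, and its wavefront set lies in $\{\xi_1'=\xi_2=0\}$, which is interior to $\cC$ away from zero.

For $n=0$ the kernel is one fixed distribution, and the limiting maps form a compact family. Fourier inversion and integration by parts, as in Lemma \ref{lem:pairing}, show that the pull-back is bounded in $\|\cdot\|$ and Lipschitz in the map. This proves the claims for $n=0$, including part (1).

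For $n\ge1$, $g_n$ is a sum over the solutions of
\begin{equation}\label{chords}
\phi_th^u_{x_+}(\zeta_1)=h^s_{x_-}(\zeta_2')
\end{equation}
of point masses in $(\zeta_2',\zeta_1)$. Their coefficients are $\vartheta_n(t)e^{-st}$ times a unitary map. The number of solutions is bounded, because unstable arcs shrink in negative time. A perturbation of the two arcs is amplified by at most $Ce^{C_0n}$, in each $C^k$ norm. Together with \eqref{limitmaps}, this gives the approximation and the H\"older bound.

Finally, for fixed $x_+$, a solution with $t\approx-n$ exists only if $x_-$ is within $Ce^{-cn}$ of a weak stable disc of bounded size. This gives the bound on the measure.

\medskip\noindent\emph{Proof of (1) for $n\geq1$.}
The current $p_n$ is a sum over boundedly many local return maps of the transversal disc, with times $t=T-n+O(1)$. These times are at least half of the shortest period. Each map contributes the current of its graph, with a smooth weight of size $e^{-t\Re s}$.

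Write $t=t_1+t_2$ with $J_{t_1}(m)=J_{-t_2}(m)^{-1}=:J$. Then $\epsilon J\le C\delta$, and $J\ge J_{\min}>1$ with $J_{\min}$ depending only on the flow. Flow the source forward by $t_1$ and the target backward by $t_2$. By \eqref{distortion}, the graph is given by
\[
(\zeta_1,J^{-2}\zeta_2)=(J^{-2}\zeta_1',\zeta_2')+\mathrm{const}+O(\delta^a)
\]
in $C^k$. These surfaces have uniformly bounded geometry. If $\varkappa>J_{\min}^{-4}$ and $\delta$ is small, their conormals lie in a fixed cone interior to $\cC$. So their currents are bounded in $\|\cdot\|$.

\medskip\noindent\emph{Proof of (2).}
Let $n\ge1$ and $p_n\neq0$. By the closing lemma, a closed orbit $\gamma$ of period $T-n+O(1)$ passes within $C\epsilon$ of $m$. By the choice of $T_\pm$, it stays within $C\delta$ of the orbit of $x_-$ during the whole interval $[0,T]$.

Let $J(\gamma)$ be the unstable Jacobian of $\gamma$, and $\ell^\sharp(\gamma)$ its prime period. By the volume lemma \cite{BR}, the points that shadow $\gamma$ for time $T$ have volume at most
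\[
Ce^{-cn}\,\ell^\sharp(\gamma)\,J(\gamma)^{-1}.
\]
The sum of $\ell^\sharp(\gamma)J(\gamma)^{-1}$ over periods in a window of fixed length is bounded. Indeed, it is comparable to the total volume of the corresponding Bowen neighbourhoods, which have bounded overlap. This proves (2).

\medskip
The parameter $s$ enters only through $Q_0(s)$ and the factors $e^{-st}$. This proves the last assertion of the proposition. \qed

\section{The Anomaly}\label{app:anomaly}

Let $\rho$ be real and $s=0$. We show that $A(0)$ is a non-zero multiple of the variance of a random distribution.

Equip $M\times M$ with the probability measure proportional to $r(x_-)r(x_+)\,dx_-dx_+$, and write $\mathbb E$ for the expectation. By Proposition \ref{prop:rescaled}(3), $g=\sum_ng_n$ converges almost everywhere and in mean square. We drop the fixed cutoff and use the global parametrisations $h^u,h^s$. Then $g$ is a random distribution in $(\zeta_2',\zeta_1)\in\R^2$, with values in real $N\times N$ matrices defined up to orthogonal changes of basis.

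The parallel sections of $\Sym^2E$ are spanned by the metric. So \eqref{A} shows that $A(0)$ is a positive multiple of $\fB$ evaluated on the covariance
\[
\mathcal K=\mathbb E\,\tr\big(g\otimes g^{\top}\big).
\]

\subsection{The covariance}

Consider the space of all positively oriented affine parametrisations of strong unstable leaves. It is $M\times\R$, the second factor recording the logarithm of the speed. The flow and the affine group act on it, and the two actions commute. The conditional measures of volume on unstable leaves are Lebesgue measures in the affine parameter. So both actions preserve the product measure.

The quotient by the flow is $M$, with the measure $r\,dx$. Up to parallel transport, $g$ does not change when a parametrisation is moved by the flow, since $s=0$ and all times $t\in\R$ are summed. The same holds on the stable side. Hence $\mathcal K$ is invariant, as a current, under translations and positive dilations of each of the two variables.

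By the Bochner--Schwartz theorem, $\mathcal K$ is the Fourier transform of a positive even measure. This measure is homogeneous of degree two in each variable. It therefore equals
\[
(v|\xi\eta|+v'\xi\eta)\,d\xi\,d\eta,\qquad|v'|\le v .
\]
Let $2u$ and $2u'$ be the differences of the unstable and of the stable coordinates of the two arguments. For $u\ne0$ we conclude that
\begin{equation}\label{covariance}
\mathcal K=\mathrm{const}\cdot v\cdot u^{-2}\,\mathrm{pf}(u'^{-2}),
\end{equation}
where the constant is non-zero and $\mathrm{pf}$ is the Hadamard finite part.

\subsection{The pairing}

Under $G_0$ we have $u=Z_1\neq0$ and $u'=Z_2'$. Fix $w$ and the direction of $z$, and put $\mu_i=Z_i'/Z_i$. Each $\mu_i$ is a function of $\theta$ that decreases strictly from $1$ to $-1$. Modulo $du$ and $du'$, \eqref{flux} gives
\[
f_0=-d(u'Z_1'+uZ_2)=-uu'\,d(\mu_1+\mu_2^{-1}).
\]
Hence, with $\mu_2^{-1}$ understood as a principal value,
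\[
f_0\wedge u^{-2}\mathrm{pf}(u'^{-2})\,du\wedge du'=-d(\mu_1+\mu_2^{-1})\wedge\frac{dZ_1}{Z_1}\wedge\frac{dZ_2}{Z_2}.
\]
The first factor, with its sign, integrates to $4$ over $\theta\in[0,1]$. The other two give $2\,d\log|z|\wedge d\sigma$. The remaining integrals of $b$, $\dot\psi_1$, $\omega$ and $\varrho$ all equal one. By \eqref{covariance}, $A(0)$ is a non-zero real multiple of $v$.

\subsection{Non-vanishing of the variance}

Suppose that $v=0$. Then $g=0$ almost everywhere, so $\sum_{n\ge1}g_n$ agrees almost everywhere with the continuous function $-g_0$. Choose $x_+$ with dense backward orbit such that this holds for almost every $x_-$. Fix a non-periodic point $x_0$ and a small $\eta>0$. Pair both sides with a bump function of $(\zeta_2',\zeta_1)/\eta$ that equals one near zero. Let $x_-$ vary in a ball around $x_0$ of radius much smaller than $\eta\delta$.

By \eqref{chords}, the successive passages of the backward orbit of $x_+$ near $x_0$ contribute functions $f_1,f_2,\dots$ of $x_-$. The function $f_j$ is supported in a slab around a weak stable leaf. The thickness $w_j$ of the slab is comparable to $\eta$ times the contraction of the unstable direction up to that passage. Since $x_0$ is not periodic, the times between passages tend to infinity as $\eta\to0$. So all the ratios $w_{j+1}/w_j$ can be made as small as we wish.

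Infinitely many passages go through the middle half of the ball. For such a $j$, consider a ball of radius $Cw_j$ centred at the passage. On a fixed fraction of it $f_j$ is an orthogonal matrix, and on another fixed fraction $f_j$ vanishes. The later functions vanish outside a fraction $O(\sum_{i>j}w_i/w_j)$ of this ball. The sum of the earlier ones oscillates there by $O(\sum_{i<j}w_j/w_i)+o(1)$ as $j\to\infty$.

For small $\eta$, the sum $\sum_jf_j$ thus has essential oscillation at least $\frac12$ on arbitrarily small balls. This contradicts its agreement with a continuous function. Hence $v>0$ and $A(0)\neq0$. \qed

\end{document}
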